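# The large deviation principle for subgraph counts in sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a joint large deviation principle for all subgraph counts, induced or not, in $G_{n,p}$. It holds at every polynomial density and at speeds from $(\log n)^{\omega(1)}$ to $n^2$. Up to an arbitrarily small error, every deviation is realised at optimal cost by a block model with boundedly many blocks, in which the neighbourhoods of boundedly many vertices are prescribed only up to relabelling. So in this range the effect found by Cohen Antonir for induced 4-cycles is the only way in which the naive mean-field approximation can fail. As an application, we reduce the upper tail problem for induced copies of any graph to a finite-dimensional problem, almost down to the appearance threshold, and show that the limiting rate exists.

## 1. Introduction

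When $p$ is constant, the atypical behaviour of $G_{n,p}$ is described by the large deviation principle of Chatterjee and Varadhan [8]. It controls all subgraph counts at once. It rests on the regularity lemma, by which every graph has nearly the same counts as a weighted graph with boundedly many blocks. Chatterjee [6] asked for a sparse regularity lemma and limit theory strong enough to handle large deviations when $p\to0$.

Work on the sparse case has concentrated on tail events. For a graph $H$, let $X_H$ be the number of its labelled copies in $G_{n,p}$, let $\Delta$ be its maximum degree, and let $m(H)=\max_{J\subseteq H}e_J/v_J$. Write $\alpha_J^*$ for the fractional independence number. The following bound is tight up to a factor $O(\log(1/p))$.

**Theorem 1.1** (Due to Janson, Oleszkiewicz and Ruciński [19])**.** *If $H$ has an edge, $\delta>0$ and $p\ge n^{-1/m(H)}$, then*
$$-\log\mathbb P\big(X_H\ge(1+\delta)\mathbb EX_H\big)\ge c(H,\delta)\cdot\begin{cases}\min_{J\subseteq H,\,e_J>0}(n^{v_J}p^{e_J})^{1/\alpha_J^*}&\text{if }p\le n^{-1/\Delta},\\ n^2p^\Delta&\text{otherwise.}\end{cases}$$

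Sharp results began with Chatterjee and Dembo [7], and continued in [2, 11, 15]. These papers justify the *naive mean-field approximation*, in which one minimises relative entropy over product measures. The resulting problem has $\binom n2$ variables, and for upper tails it was solved in [5, 21]. Cook, Dembo and Pham [13] proved the approximation for joint upper tails when $p\gg n^{-1/(\Delta+1)}$ (see also [12]), and for upper tails of induced counts in a polynomial range of $p$. Harel, Mousset and Samotij [17] and Basak and Basu [3] settled the localised regime for regular graphs. Stars were treated in [1], and irregular graphs with $p\gg n^{-1/\Delta}$ in [4].

Cohen Antonir [9] computed the upper tail for induced 4-cycles and found that the naive mean-field approximation can be false. It is cheaper to ask for *some* copy of $K_{k,t}$ than to plant a fixed one. Cohen Antonir, Harel, Mousset and Samotij [10] found the same effect for connected irregular graphs. They proved an entropy-corrected formula for $X_H$, a minimum over subgraphs of $K_n$, down to $p=n^{-1/\Delta-\varepsilon_H}$ or the appearance threshold, whichever is larger, up to polylogarithmic factors.

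In this paper we treat arbitrary events about all counts simultaneously, and we show that a variational problem of bounded dimension suffices.

Fix $h\ge2$ and let $\mathcal F$ be the set of graphs on $[h]$. A *weighted graph* $w$ assigns a number $w_e\in[0,1]$ to each pair of vertices, and $G_w$ contains each pair $e$ independently with probability $w_e$. A *copy* of $F\in\mathcal F$ is an injection $\phi$ from $[h]$ to the vertex set. Its *weight* is $\prod_{e\in F}w_{\phi(e)}$. Let $X_F(w)$ be the total weight of all copies, and let $X_F=X_F(G_{n,p})$. The number of labelled induced copies of $H\in\mathcal F$ is
$$X_H^{\rm ind}=\sum_{F\supseteq H}(-1)^{e_F-e_H}X_F.\tag{1.1}$$

A density $p=p(n)$ and a speed $r=r(n)$ are *admissible* if, for some fixed $\gamma>0$,
$$n^{-2}\le p\le\tfrac12,\qquad(\log n)^{\omega(1)}\le r\le n^2,\qquad p\le n^{-\gamma}\ \text{ or }\ r\ge n^{1+\gamma}.$$
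For small $\gamma$, the last condition only excludes speeds at which, by Theorem 1.1, no count can exceed its mean by a constant factor. The scale of $X_F$ at speed $r$ is
$$z_F=\max\{z:\mathbb P(X_F\ge z)\ge e^{-r}\}.$$
Fix any $b_F\ge z_F$, and put $\mathbf X(w)=(X_F(w)/b_F)_{F\in\mathcal F}$ and $\mathbf X=\mathbf X(G_{n,p})$.

**Definition.** A *model* $(S,w)$ consists of a set $S\subseteq[n]$ of *hubs* and a weighted graph $w$ on $[n]$ that takes values in $\{0,1\}$ on pairs meeting $S$. The *type* of a vertex outside $S$ is its neighbourhood in $S$. Let $n_A$ be the number of vertices of type $A$, and let $\bar n_A=(n-|S|)p^{|A|}(1-p)^{|S|-|A|}$. The *cost* of the model is
$$\tau(S,w)+\sum_{e\cap S=\emptyset}I_p(w_e),\qquad\text{where }\ \tau(S,w)=\sum_{A\subseteq S}n_A\log\frac{n_A}{\bar n_A}$$
and $I_p(q)=q\log\frac qp+(1-q)\log\frac{1-q}{1-p}$. The *load* of $a\notin S$ is $\sum_{b\notin S}I_p(w_{ab})$. A *$k$-block model* is one for which $[n]$ splits into at most $k$ blocks, each hub being a block, so that $w_{ab}$ depends only on the blocks of $a$ and $b$.

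For $S=\emptyset$ this is the naive mean-field cost. The constructions of [9] correspond to $k$ hubs with $t\gg np^k$ common neighbours. They cost about $t\log(t/(np^k))$ instead of $tk\log(1/p)$.

For $\mathcal A\subseteq\mathbb R^{\mathcal F}$, let $\mathcal A^\varepsilon$ be its open $\varepsilon$-neighbourhood in the maximum norm. Let $\Psi_{k,\eta}(\mathcal A)$ be the infimum of the costs of $k$-block models with $\mathbf X(w)\in\mathcal A$ and all loads at most $\eta r$.

Call a function of $n$ *tame* if it is definable, with parameters, in $(\mathbb R,+,\cdot,<,\exp)$. Every function built from arithmetic operations, $\exp$ and $\log$ is tame, for example $cn^{-\alpha}(\log n)^\beta$. Some such assumption is needed for limits to exist, since an arbitrary $p$ can oscillate between regimes. Our main result is the following.

**Theorem 1.2.** *Let $p,r$ be admissible, and let $p$, $r$ and all $b_F$ be tame. Then $\mathbf X$ satisfies a large deviation principle with speed $r$ and good rate function*
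$$I(x)=\lim_{\varepsilon\to0}\ \lim_{\eta\to0}\ \lim_{k\to\infty}\ \liminf_{n\to\infty}\ \frac{\Psi_{k,\eta}(\{x\}^\varepsilon)}{r}.$$
*For tame $p$ and $r$, one can always choose tame $b_F=\Theta(z_F)$.*

Since $h$ is arbitrary, the Dawson–Gärtner theorem [14] gives the principle for the counts of all finite graphs together. For constant $p$ and $r=n^2$, this is the topology used in [8]. Theorem 1.2 follows from a statement that needs no tameness.

**Theorem 1.3.** *Fix $h,\gamma,\varepsilon,\Lambda$. For every small enough $\eta>0$ there is $k_0$ such that the following holds for all admissible $p,r$, all fixed $k\ge k_0$, all large $n$ and all $\mathcal A\subseteq\mathbb R^{\mathcal F}$.*

1. *If $\mathbb P(\mathbf X\in\mathcal A)\ge e^{-\Lambda r}$, then $\Psi_{k,\eta}(\mathcal A^\varepsilon)\le-\log\mathbb P(\mathbf X\in\mathcal A)+\varepsilon r$.*
2. *If $\Psi_{k,\eta}(\mathcal A)\le\Lambda r$, then $-\log\mathbb P(\mathbf X\in\mathcal A^\varepsilon)\le\Psi_{k,\eta}(\mathcal A)+\varepsilon r$.*

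The number of blocks depends on none of $n$, $p$ and $r$. We apply this to the problem studied in [9].

**Theorem 1.4.** *Let $H$ be any graph with an edge, let $X$ be $X_H^{\rm ind}$ or $X_H$, and suppose that $n^{-1/m(H)}(\log n)^{\omega(1)}\le p\ll1$. Let $\Psi_k(\delta)$ be the least cost of a $k$-block model with $\mathbb EX(G_w)\ge(1+\delta)\mathbb EX$.*

1. *For $0<\varepsilon<\delta$ there is $k=k(H,\delta,\varepsilon)$ such that, for large $n$,*
$$(1-\varepsilon)\Psi_k(\delta-\varepsilon)\le-\log\mathbb P\big(X\ge(1+\delta)\mathbb EX\big)\le(1+\varepsilon)\Psi_k(\delta+\varepsilon).$$
2. *If $p$ is tame, there is a tame speed $r$ at which $X/\mathbb EX$ satisfies a large deviation principle. For all but countably many $\delta>0$, the ratio $-r^{-1}\log\mathbb P(X\ge(1+\delta)\mathbb EX)$ has a finite, positive limit.*

We do not solve these variational problems in closed form. Some lower bound on $r$ is necessary, because Poisson behaviour takes over within a polylogarithmic factor of the threshold [10, 17]. Deviations that are $o(z_F)$ are not resolved, so our results do not contain the lower tail estimates of [20].

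The proof uses the moment lemma of [17], the entropy bound of [16, 19], and the idea of removing correlations by exposing random coordinates, as in [18, 20]. The entropy gained by relabelling the neighbours of hubs comes from [9, 10].

### Organisation of the paper

Section 2 collects tools. Section 3 turns a rare event into a model with polylogarithmically many hubs. Section 4 determines $z_F$ up to constants and proves the lower bounds on probabilities. Section 5 bounds the number of hubs. Section 6 bounds the number of blocks and proves Theorem 1.3. Section 7 proves Theorems 1.2 and 1.4.

## 2. Main tools

Throughout, $p,r$ are admissible and $n$ is large, so every fixed power of $\log n$ is $r^{o(1)}$. We put $L=\log(1/p)\le2\log n$ and $K_0=\lceil3/\gamma\rceil$. The constants $C,c>0$ depend only on $h$. Elements of $[h]$ are called *positions*. Graphs are identified with their edge sets and with $0/1$ weighted graphs, and $\vee$ is the entrywise maximum.

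### 2.1. Entropy and second moments

Let $\psi(a,b)=a\log(a/b)-a+b$ and $\kappa(a,b)=\max\{0,a\log(a/b)\}$. Both are convex and homogeneous in $(a,b)$, hence subadditive. We have $I_b(a)\ge\psi(a,b)$ and $\tau=\sum_A\psi(n_A,\bar n_A)$. Using $(a-b)^2\le2\max\{a,b\}\psi(a,b)$, for $0<\eta\le1$ we get
$$\kappa(a,3b)\le\psi(a,b),\qquad\max\{a,b\}\le8\eta^{-2}\psi(a,b)\ \text{ whenever }|a-b|>\eta b.\tag{2.1}$$
If $p\le n^{-\gamma}$ and $|A|>K_0$, then $|A|L\ge3\log n$. So for every integer $j\ge0$,
$$\psi(j,\bar n_A)\ge\kappa(j,12\bar n_A)\ge j|A|L/2.\tag{2.2}$$

**Lemma 2.1.** *Let $w$ be defined on a set of pairs, with $I=\sum_eI_p(w_e)=O(r)$. An event about these pairs that has probability at least $n^{-O(1)}$ in $G_w$ has probability at least $e^{-I-o(r)}$ in $G_{n,p}$.*

*Proof.* Under $G_w$, the log-likelihood ratio has mean $I$ and is a sum of independent terms, each at most $L$ and with nonnegative mean. Since $t\log^2t\le C(1+L)\psi(t,1)$ for $t\le1/p$, its variance is $O(r\log n)$. By the one-sided Bernstein inequality, it exceeds $I+r^{2/3}$ with probability $n^{-\omega(1)}$. Change measure on the rest of the event. ∎

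For a given $F$, the *influence* $f_a(w)$ of a vertex $a$ is the weight of the copies whose image contains $a$. Let $f_a^*(w)$ be the maximum of $f_a(w\vee\Gamma)$ over graphs $\Gamma$ with at most $h^2$ edges.

**Lemma 2.2.** *Let $\mathbf w$ be a random weighted graph with independent entries and mean $w$. Then $\mathbb Ef_a(\mathbf w)^2\le f_a(w)f_a^*(w)$. If the entries meeting $S$ are deterministic, then $\operatorname{Var}X_F(\mathbf w)\le\sum_{a\notin S}f_a(w)f_a^*(w)$.*

*Proof.* The expected product of the weights of $\phi$ and $\phi'$ is at most the weight of $\phi$ in $w$ times the weight of $\phi'$ in $w\vee\phi(F)$. In the second statement, copies with no common vertex outside $S$ have independent weights. ∎

### 2.2. Counts up to logarithmic factors

For a set of edges $P\subseteq F$, define
$$N_P(m)=\max\Big\{\prod_{v\in[h]}s_v:\ 1\le s_v\le n,\ \ s_us_v\le m\text{ for }uv\in P\Big\},\qquad M_F=\max_{P\subseteq F}N_P(r)p^{e_F-|P|}.$$
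Then $M_F\ge1$. Replacing $s_v$ by $\max\{1,s_v/t\}$ shows that $N_P(tm)\le t^hN_P(m)$ for $t,m\ge1$.

**Lemma 2.3.** *Let $\Phi$ be a set of copies that map $P$ into a fixed graph with at most $m/2$ edges. Then $|\Phi|\le N_P(m)$.*

*Suppose further that $|\Phi|\ge N_P(m)/\lambda$, that $xz\in P$, and that $\phi_y$ is determined on $\Phi$ by $(\phi_x,\phi_z)$, where $y\ne x,z$. Then one of $\phi_x,\phi_y,\phi_z$ is constant on at least $\lambda^{-h!}|\Phi|$ members of $\Phi$.*

*Proof.* Let $\phi$ be uniform in $\Phi$, and let $\mathrm H$ denote entropy. For an order $\prec$ of $[h]$, put $\xi_v=\mathrm H(\phi_v\mid\phi_u:u\prec v)$. Then $0\le\xi_v\le\log n$, $\sum_v\xi_v=\log|\Phi|$, and $\xi_u+\xi_v\le\mathrm H(\phi_u,\phi_v)\le\log m$ for $uv\in P$. This proves the first claim.

Average $\xi$ over all orders. The average satisfies the same constraints, and its coordinate $y$ cannot be increased by more than $\log\lambda$ without violating one. Hence some upper constraint involving $y$ has slack at most $\sigma=h!\log\lambda$ in *every* order. Put the positions of this constraint last. There are three cases.

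- The constraint is $\xi_y\le\log n$. Then $\xi_y=0$, so $\mathrm H(\phi_y)\le\log n\le\sigma$.
- It belongs to an edge $yv$ with $v\ne x,z$. Then $\log m-\sigma\le\mathrm H(\phi_y,\phi_v\mid\phi_x,\phi_z)\le\mathrm H(\phi_v\mid\phi_y)\le\log m-\mathrm H(\phi_y)$.
- It belongs to $yx$, or symmetrically to $yz$. Then $\log m-\sigma\le\mathrm H(\phi_x,\phi_y\mid\phi_z)=\mathrm H(\phi_x\mid\phi_z)\le\log m-\mathrm H(\phi_z)$.

A variable of entropy at most $\sigma$ has an atom of mass at least $e^{-\sigma}$. ∎

Given distinct positions $x,z,y$ and a set $\mathcal T$ of ordered triples, let $X_F^{\mathcal T}(w)$ be the weight of the copies with $(\phi_x,\phi_z,\phi_y)\in\mathcal T$.

**Lemma 2.4.** *With probability $1-e^{-\omega(r)}$, the graph $Y=G_{n,p}$ is* good, *in the following sense. Let $m\ge r$, let $u$ be a weighted graph of total weight at most $m$, and put $W=p\vee Y\vee u$ and $M'=(m\log^3n/r)^hM_F$.*

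1. *We have $X_F(W)\le M'$.*
2. *Let $xz\in F$. Suppose that in the triples $(a,a',b)\in\mathcal T$ the vertex $b$ is determined by $(a,a')$, and that $\sum_{\mathcal T}W_{aa'}\le m$. Suppose also that every vertex $a$ occurring anywhere in $\mathcal T$ has $f_a^*(W)\le\theta M'$, where $1/n\le\theta\le1$. Then $X_F^{\mathcal T}(W)\le C\theta^cM'$.*

*Proof.* We use the following result of [17]; see also [9, Lemma 2.4]. Let $g$ be a polynomial of degree at most $d$ in the edge indicators, with nonnegative coefficients. Then for $t>0$ and $j\in\mathbb N$,
$$\mathbb P\big(g(Y)\ge t,\text{ and no }\Gamma\subseteq Y\text{ with }|\Gamma|\le dj\text{ has }\mathbb E[g\mid\Gamma\subseteq G_{n,p}]\ge t/2\big)\le2^{-j}.$$
Take an integer $m\ge r$, a graph $\mathbf u$ with at most $m$ edges, and let $X$ be either $X_F$ or some $X_F^{\mathcal T'}$ with $|\mathcal T'|\le m$. Apply the result to $g(Y)=X(p\vee Y\vee\mathbf u)$, with $j=\lfloor m\log^2n/h^2\rfloor$ and $t$ a power of two in the range $n^{\pm O(1)}$. There are $n^{O(m)}$ choices for each $m$. So with probability $1-e^{-\omega(r)}$, for every choice there is $\Gamma\subseteq Y$ with
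$$|\Gamma|\le m\log^2n,\qquad X(p\vee Y\vee\mathbf u)\le C\,X(p\vee\Gamma\vee\mathbf u).\tag{2.3}$$
Fix such a $Y$.

For (1), let $\mathbf u=G_u$, so that $X_F(W)\le\mathbb EX_F(p\vee Y\vee\mathbf u)$. The event $|\mathbf u|>4m$ contributes $n^{-\omega(1)}$. Otherwise apply (2.3), sort the copies by the set $P$ of edges mapped into $\Gamma\cup\mathbf u$, and use Lemma 2.3.

For (2), first raise $u$ to $W$ on the pairs $aa'$ of $\mathcal T$. This leaves $W$ unchanged, and $u$ now has total weight at most $2m$. Let $\mathbf u=G_u$ and $\mathbf W=p\vee Y\vee\mathbf u$, so that $W\le\mathbb E\mathbf W\le2W$. Let $\mathcal T'$ consist of the triples with $aa'\in\mathbf u$, and put $\xi=X_F^{\mathcal T'}(\mathbf W)$. Then $X_F^{\mathcal T}(W)\le\mathbb E\xi$.

Again we may discard the event $|\mathbf u|>4m$. By (2.3), there are a set $P\ni xz$ and a family $\Phi$ of copies counted by $\xi$, all mapping $P$ into $\Gamma\cup\mathbf u$, with $|\Phi|p^{e_F-|P|}\ge c\xi$. Lemma 2.3, with $\lambda=M'/(c\xi)$, gives a vertex $a$ of $\mathcal T$ with $f_a(\mathbf W)\ge cM'(\xi/M')^{h!+1}$. By Lemma 2.2 and (1), the sum of $\mathbb Ef_a(\mathbf W)^2$ over the vertices of $\mathcal T$ is at most $C\theta M'^2$. Jensen's inequality finishes the proof. ∎

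## 3. From rare events to models

This section is devoted to the following statement.

**Proposition 3.1.** *There is a power $\ell$ of $\log n$, with exponent depending only on $h$, such that the following holds. Suppose that the event $\{X_F=x_F\text{ for all }F\}$ has probability $e^{-r_0}$, where $r_0=O(r)$. Then there is a model $(S,w)$ with $|S|\le\ell$, cost at most $r_0+o(r)$, all loads $o(r)$, and*
$$|X_F(w)-x_F|\le M_F/\log^{5h}n\qquad\text{for all }F.$$
*If $r\ge n^{1+\gamma}$, we may take $S=\emptyset$.*

*Proof.* Let $Y$ be $G_{n,p}$ conditioned on the event and on being good. The conditioning has probability at least $e^{-r_0}/2$. Put
$$\lambda=\log^{5h}n,\qquad T=\lceil\lambda^{13}\rceil,\qquad\rho=\lambda^{-16},\qquad\ell=\lambda^{C_1+2},$$
where $C_1=C_1(h)$ is chosen at the end. Let $R_1,\dots,R_T$ be independent copies of $G_{n,\rho}$, independent of $Y$. Write $\langle S\rangle$ for the set of pairs meeting $S$.

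**Step 1: exposure.** We construct increasing vertex sets $S_i$, increasing sets of pairs $E_i$ and $Q_i$, and a filtration $(\mathcal G_i)$. All are trivial for $i=0$. Once $S_{i+1}$ and $E_{i+1}$ are chosen, set
$$Q_{i+1}=Q_i\cup\langle S_{i+1}\rangle\cup E_{i+1}\cup R_{i+1}.$$
Let $\mathcal G_i^+$ be generated by $\mathcal G_i$ and $(S_{i+1},E_{i+1},R_{i+1})$. Let $\mathcal G_{i+1}$ be generated by $\mathcal G_i^+$ and the values of $Y$ on $Q_{i+1}$. Put $q_e^i=\mathbb E[Y_e\mid\mathcal G_i]$ if $e\notin Q_i$, and $q_e^i=\mathbb E[Y_e\mid\mathcal G_j^+]$ if $e\in Q_{j+1}\setminus Q_j$ with $j<i$. Then $(q_e^i)_i$ is a martingale, frozen just before $e$ is exposed.

To choose $S_{i+1}$ and $E_{i+1}$, let
$$u_e^i=\max_{j\le i}I_p(q_e^j),\qquad W^i=p\vee Y\vee\min\{1,u^i\}.$$
By (2.1), $q^i\le8W^i$. Call stage $i$ *regular* if $\sum_eu_e^i\le r\log^{3/2}n$. At an irregular stage, keep $S_{i+1}=S_i$ and $E_{i+1}=E_i$. At a regular stage:

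- $S_{i+1}$ consists of the vertices $a$ with $\sum_bu_{ab}^i\ge r/\log n$, or with $f_a^*(W^i)\ge\lambda^{-C_1}M_F$ for some $F$;
- $E_{i+1}$ consists of the pairs $e$ for which the partial derivative $\partial_eX_F(W^i)$ is at least $\lambda^2M_F/r$ for some $F$.

These sets increase because $u^i$ does. At a regular stage, Lemma 2.4(1) gives
$$X_F(W^i\vee\Gamma)\le\lambda M_F\qquad\text{whenever }|\Gamma|\le h^2r.\tag{3.1}$$
Take $\Gamma$ to be up to $r$ pairs of $E_{i+1}$, or the union of the graphs that attain $f_a^*$ for up to $r$ vertices of $S_{i+1}$. This shows that $|E_{i+1}|=O(r/\lambda)$ and $|S_{i+1}|\le\ell$. The *history* $(S_i,E_i)_{i\le T}$ is determined by listing each element with its time of entry, so it takes $e^{o(r)}$ values.

**Step 2: entropy.** Suppose that for each history and each value of $(R_i)_i$ we have a function $\Pi\ge0$ with $\mathbb E\Pi(G_{n,p})\le e^{o(r)}$, uniformly. Summing over histories and using Jensen's inequality, the function belonging to the actual history satisfies
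$$\mathbb E\log\Pi(Y)\le r_0+o(r).\tag{3.2}$$

Let $\pi(q,1)=q/p$ and $\pi(q,0)=(1-q)/(1-p)$. When the history and the $R_i$ are fixed, $q_e^T$ is a function of the coordinates exposed before $e$; set it equal to $p$ where it is undefined. So $\prod_e\pi(q_e^T,Y_e)$ has mean one under $G_{n,p}$, and (3.2) gives
$$\mathbb E\sum_eI_p(q_e^T)=O(r).\tag{3.3}$$

The submartingale $I_p(q_e^i)$ lies in $[0,L]$. Integrating Doob's maximal inequality over $[n^{-2},L]$ gives $\mathbb E\sum_eu_e^T=O(r\log n)$. Hence all stages are regular with probability $1-o(1)$.

We also have $\mathbb EI_p(q_e^{i+1})=\mathbb EI_p(q_e^i)+\mathbb EI_{q_e^i}(q_e^{i+1})$. By (3.3), we can fix $i<T$ such that $q=q^i$ and $q'=q^{i+1}$ satisfy
$$\mathbb E\sum_eI_{q_e}(q_e')+\mathbb E\sum_{e\in Q_{i+1}\setminus Q_i}I_p(q_e')=O(r/T).\tag{3.4}$$

**Step 3: the model and its cost.** Write $S=S_{i+1}$, $E=E_{i+1}$, $R=R_{i+1}$, $W=W^i$ and $Q=Q_i\cup\langle S\rangle\cup E$. Define $w=Y$ on $\langle S\rangle\cup E$, $w=p$ on the rest of $Q$, and $w=q$ off $Q$. If stage $i$ is regular, all loads are at most $r/\log n+|E|L=o(r)$. By convexity and (3.4),
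$$\mathbb E\sum_{e\cap S=\emptyset}I_p(w_e)\le\mathbb E\sum_{e\notin Q_i}I_p(q_e)+o(r)\le\mathbb E\sum_{e\notin Q_{i+1}}I_p(q_e')+o(r).\tag{3.5}$$

Suppose that $p\le n^{-\gamma}$, and fix $0<\xi<1$ and a set $S$ with $|S|\le\ell$. In $G_{n,p}$, each vector $(n_A)_A$ has probability at most $e^{-\tau}$. By (2.2),
$$\mathbb Ee^{(1-\xi)\tau(S,G_{n,p})}\le\prod_{A\subseteq S}\sum_{j=0}^ne^{-\xi\psi(j,\bar n_A)}\le(n+1)^{(\ell+1)^{K_0}}\prod_{|A|>K_0}\big(1+2p^{\xi|A|/2}\big)=e^{o(r)}.$$
Apply (3.2) to $\Pi=e^{(1-\xi)\tau(S,Y)}\prod_{e\notin Q_{i+1}}\pi(q_e',Y_e)$. Since $\xi$ is arbitrary, (3.5) shows that the expected cost is at most $r_0+o(r)$.

If $r\ge n^{1+\gamma}$, omit the first factor of $\Pi$ and use the model $(\emptyset,w)$. This adds at most $\ell nL=o(r)$ to the sum in (3.5), and all loads are at most $nL=o(r)$.

In both cases, for every fixed $\xi>0$ the cost is at most $r_0+\xi r$ with probability bounded away from zero. It remains to show that the counts are correct with probability $1-o(1)$.

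**Step 4: the counts.** Fix $F$ and write $M=M_F$. All expectations in this step are restricted to the $\mathcal G_i$-measurable event that stage $i$ is regular.

Let $Y'$ equal $w$ on $Q$ and $Y$ elsewhere. It differs from $Y$ only on $R_1\cup\dots\cup R_i$, so
$$\mathbb E|X_F(Y')-x_F|\le h^2T\rho\,\mathbb EX_F(p\vee Y)=O(M/\lambda^2).\tag{3.6}$$

Let $\mathcal G$ be generated by $\mathcal G_i$, $S$, $E$ and the values of $Y$ on $Q$. Then $w$ is $\mathcal G$-measurable, and $R$ is independent of $(\mathcal G,Y)$. Replacing $Y'$ by $w$ one edge of $F$ at a time gives
$$X_F(Y')-X_F(w)=\sum_{e\notin Q}(Y_e-q_e)D_e.$$
Here $D_e$ is a multilinear polynomial in the variables $Y_{e'}$, $e'\notin Q\cup\{e\}$, with nonnegative $\mathcal G$-measurable coefficients. Since $w\vee Y'\le8W$ and $e\notin E$,
$$D_e\le C\partial_eX_F(W)\le C\lambda^2M/r,\qquad\sum_{e\notin Q}W_eD_e\le C\lambda M.\tag{3.7}$$

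Obtain $\bar D_e$ from $D_e$ by replacing each $Y_{e'}$ with $Y_{e'}\mathbf 1_{e'\in R}/\rho$. It is $\mathcal G_{i+1}$-measurable, and averaging $\mathbf 1_{e\notin R}\bar D_e$ over $R$ gives $(1-\rho)D_e$. Therefore
$$\mathbb E\big|\mathbb E[X_F(Y')\mid\mathcal G]-X_F(w)\big|\le2\,\mathbb E\sum_{e\notin Q_{i+1}}|q_e'-q_e|\bar D_e.\tag{3.8}$$

Put $\beta=\lambda^5M/r$. By (2.1), $|q_e'-q_e|\le\lambda^{-3}q_e+8\lambda^6I_{q_e}(q_e')$. By (3.4) and (3.7), the terms with $\bar D_e\le\beta$ contribute $O(M/\lambda^2+\lambda^6\beta r/T)=O(M/\lambda^2)$.

In the other terms, bound $|q_e'-q_e|$ by $q_e+q_e'$, and replace $q_e'$ by $Y_e$ inside the expectation. These terms contribute at most $C\beta^{-1}\mathbb E\sum_{e\notin Q}W_e\bar D_e^2$.

For $b\notin S\cup e$, consider the part of $\partial_eX_F(W)$ that comes from copies containing $b$. Let $\chi_e$ be its maximum over $b$. Every variable of $D_e$ has an endpoint outside $S\cup e$, so
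$$\mathbb E_R\bar D_e^2\le D_e\big(D_e+C\rho^{-h^2}\chi_e\big).$$
Let $E^*=\{e\notin Q:\chi_e>\rho^{h^2}M/r\}$. By (3.7), the remaining terms of (3.8) contribute at most
$$O(M/\lambda^2)+C\rho^{-h^2}\,\mathbb E\sum_{e\in E^*}W_e\chi_e.$$

By (3.1), $\sum_{e\in E^*}W_e\le h^2\lambda\rho^{-h^2}r$. Form $\mathcal T$ from both orientations of each $e\in E^*$, followed by the vertex $b$ that attains $\chi_e$. Then $\sum_{E^*}W_e\chi_e$ is at most a sum of boundedly many terms $X_F^{\mathcal T}(W)$, and $\mathcal T$ avoids $S$. Apply Lemma 2.4(2) with $\theta=\lambda^{-C_1}$ and $m=2h^2\lambda\rho^{-h^2}r$. For large $C_1$, it shows that the last display is $O(M/\lambda^2)$.

Together with (3.6), this gives $\mathbb E|X_F(w)-x_F|=O(M/\lambda^2)$. Markov's inequality completes the proof. ∎

## 4. Profiles and lower bounds

From now on we must control counts up to constant factors. We do so with an optimisation problem that has one variable for each position and each edge.

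A *pattern* is a pair of disjoint sets $S',U'\subseteq[h]$. An edge of $F$ is *free* unless it joins $S'$ to $U'$. For $x\in U'$, let $J_x$ be the set of $F$-neighbours of $x$ in $S'$; for other $x$, let $J_x=\emptyset$. Put $\bar x=J_x\cup\{x\}$, and $\bar e=\bar x\cup\bar y$ for $e=xy$. Write $s(I)=\prod_{v\in I}s_v$.

**Definition.** Let $B\ge1$. A *$B$-profile* consists of a pattern, numbers $s_v\in[1,Bn]$ with $s_v\le B\ell$ on $S'$, and numbers $t_e\in(0,1]$ for the free edges, such that
$$s(\bar e)\,\kappa(t_e,Bp)\le Br\quad(e\text{ free}),\qquad s(J_x)\,\kappa(s_x,Bnp^{|J_x|})\le Br\quad(x\in U').\tag{4.1}$$
Its *value* is $\prod_vs_v\prod_et_e$. Let $Z_F=Z_F(r)$ be the supremum of the values of $1$-profiles.

One should think of $s_v$ as the number of choices for position $v$. For $x\in U'$, there are $s_x$ choices for each choice of the hubs in $J_x$. The main results of this section are the following.

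**Proposition 4.1.** *We have $\mathbb P(X_F^{\rm ind}\ge cZ_F)\ge e^{-r}$. For every $\Lambda$ there is $C_\Lambda$ with $\mathbb P(X_F\ge C_\Lambda Z_F)\le e^{-\Lambda r}$. In particular, $z_F=\Theta(Z_F)$.*

**Proposition 4.2.** *Let $(S,w)$ be a model with $|S|=O(1)$ and cost $I\le\Lambda r$.*

1. *An isomorphism-invariant event that has probability at least $n^{-O(1)}$ in $G_w$ has probability at least $e^{-I-o(r)}$ in $G_{n,p}$.*
2. *If all loads are at most $\eta r$, for a fixed $\eta>0$, then $\operatorname{Var}X_F(G_w)=O(\eta Z_F^2)$. The constant depends only on $h,\gamma,\Lambda$.*

We begin with two observations. Taking the empty pattern and $t_e\in\{p,1\}$ gives
$$Z_F\ge\max\{1,\ M_F/(2\log n)^h\}.\tag{4.2}$$
So the errors in Proposition 3.1 are $o(Z_F)$. Next, for constant $B$,
$$\text{every $B$-profile has value at most }B^{h^2}Z_F(r).\tag{4.3}$$
Indeed, replacing $s_v$ by $\max\{1,s_v/B\}$ and $t_e$ by $t_e/B$ gives a $1$-profile. (If $s_x$ becomes $1$, the constraint of $x$ has a polylogarithmic left side.) In particular, $Z_F(Br)\le B^{h^2}Z_F(r)$.

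### 4.1. From weighted graphs to profiles

**Definition.** A *$B$-frame* $(w,S,U)$ is a weighted graph on at most $Bn$ vertices, with disjoint vertex sets $S,U$, that satisfies the following conditions. We have $|S|\le\ell$. All weights between $U$ and $S$ are $0$ or $1$, and each vertex of $U$ has at most $B$ neighbours in $S$. Finally,
$$\sum_e\kappa(w_e,Bp)+\sum_{J\subseteq S,\ |J|\le h}\kappa(N(J),Bnp^{|J|})\le Br,$$
where the first sum omits the pairs between $U$ and $S$, and $N(J)=\sum_{a\in U}\prod_{b\in J}w_{ab}$.

The *pattern* of a copy $\phi$ is $(\phi^{-1}(S),\phi^{-1}(U))$. Loads are defined as for models.

**Lemma 4.3.** *Let $w$ have at most $4n$ vertices and take values in $\{0,1\}$ on pairs meeting $S$, where $|S|\le\ell$. Suppose that*
$$\sum_{e\cap S=\emptyset}I_p(w_e)+\sum_A\kappa(n_A,12\bar n_A)\le\Lambda r,$$
*as holds for every model of cost at most $\Lambda r$. Fix $K\ge K_0$. If $p\le n^{-\gamma}$, let $U$ be the set of vertices outside $S$ with at most $K$ neighbours in $S$. Otherwise let $U=\emptyset$. Then $(w,S,U)$ is a $B$-frame with $B=B(\Lambda,K)$.*

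*Proof.* Pairs inside $S$ contribute $o(r)$. If $p>n^{-\gamma}$, so do all pairs meeting $S$. Otherwise, by (2.2), the vertices outside $S\cup U$ send at most $2\Lambda r/L$ edges to $S$. By subadditivity, any numbers $m_A\ge0$ satisfy
$$\sum_J\kappa\Big(\sum_{A\supseteq J,\,|A|\le K}m_A,\ 12np^{|J|}\Big)\le2^K\sum_A\kappa(m_A,12\bar n_A).\tag{4.4}$$
Apply this with $m_A=n_A$. ∎

Let $\Phi$ be a set of copies of positive weight in a $B$-frame, all with the same pattern, and let $\Sigma$ be their total weight. Choose $\phi\in\Phi$ with probability proportional to its weight. Call an order $\prec$ of $[h]$ *allowed* if every $x$ comes after $J_x$. Let $1/s_v^\prec$ be the conditional probability of the observed value of $\phi_v$, given the observed values at earlier positions. Let $s_v\ge1$ be the geometric mean of $s_v^\prec$ over allowed orders, and let $t_e=w_{\phi(e)}$.

**Lemma 4.4.** *Let $I\subseteq[h]$, and let $g\ge0$ be a function on the restrictions to $I$ of members of $\Phi$. Then*
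$$\mathbb E\big[s(I)g(\phi|_I)\big]\le\sum g,\qquad\text{and}\qquad\mathbb E\big[s_x/N(\phi(J_x))\big]\le1\ \text{ for }x\in U'.\tag{4.5}$$
*There is $B'=B'(B,h)$ such that, with probability at least $3/4$, the pair $(s,t)$ is a $B'$-profile of value $\Sigma$ with $s(\bar v)\le B'n$ for all $v$ and $s_v\le B'|S|$ on $S'$.*

*Proof.* By the AM–GM inequality, it suffices to prove (4.5) for one allowed order. The first expectation is then $\sum_{\phi\in\Phi}g(\phi|_I)\prod_{v\notin I}(s_v^\prec)^{-1}$. For fixed $\phi|_I$, summing the product over the other positions, from last to first, gives at most $1$. The second bound holds because, given the earlier positions, $\phi_x$ has at most $N(\phi(J_x))$ possible values.

Apply (4.5) to the following functions:

- $g=\kappa(w_{\phi(e)},Bp)$ on $I=\bar e$;
- $g=\kappa(N(\phi(J_x)),Bnp^{|J_x|})$ on $I=J_x$;
- $g=1$ on $I=\bar v$.

Each value of $\phi_x$ leaves at most $B^h$ choices for $\phi|_{J_x}$. So the three sums are $O(r)$, $O(r)$ and $O(n)$, and the last is at most $|S|$ when $v\in S'$. Markov's inequality gives all the constraints. The value is $\Sigma$ because $\prod_vs_v$ is the reciprocal of the probability of $\phi$. ∎

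**Corollary 4.5.** *In a $B$-frame, $X_F(w)=O_B(Z_F)$. A vertex $a\notin S$ of load at most $\eta r$ has $f_a^*(w)=O_B((\eta+r^{-1/2})Z_F)$.*

*Proof.* The first claim follows from Lemma 4.4 and (4.3), applied to each pattern. For the second, we may assume $\eta\le1$. Add the graph $\Gamma$ that attains $f_a^*$, and remove its vertices from $U$. Then add $j=\lfloor\min\{1/\eta,\sqrt r\}\rfloor$ clones of $a$ outside $S\cup U$, with weight $p$ among them and $a$. Each adds at most $\eta r+(\ell+h^2)L$ to the frame sum, taken with $B\ge3$. So we still have an $O_B(1)$-frame, and its count is at least $jf_a^*(w)$. ∎

### 4.2. Lower bounds

*Proof of Proposition 4.1.* The vector of counts takes $n^{O(1)}$ values. So the second claim follows from Proposition 3.1, Lemma 4.3 and Corollary 4.5.

For the first, take a $1$-profile of value at least $Z_F/2$. Fix disjoint sets $V_1,\dots,V_h$ of size $n_1=\lfloor n/h\rfloor$, and put $k_v=\lceil s_v/(4h)\rceil\le s_v$. For $v\notin U'$, select $k_v$ vertices of $V_v$. For each $x\in U'$ and each choice of selected vertices for the positions in $J_x$, require that they have at least $k_x$ common neighbours in $V_x$.

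If $k_x=1$, such a requirement has probability at least $p^h$. Otherwise $k_x/n_1\le s_x/n$, and the standard binomial bound gives probability at least
$$(n+1)^{-1}e^{-\kappa(k_x,\,n_1p^{|J_x|})}\ge(n+1)^{-1}e^{-\kappa(s_x,\,np^{|J_x|})}.$$
By Harris's inequality and (4.1), all requirements hold with probability at least $e^{-hr-o(r)}$. Expose the pairs involved, and select $k_x$ common neighbours for each requirement.

Consider the $\prod_vk_v$ copies that follow these selections. For each free edge $e$, give weight $t_e\vee p$ to its at most $s(\bar e)$ images. Give weight $p$ to all other unexposed pairs. Since $I_p(t\vee p)\le\kappa(t,p)$, this costs at most $h^2r$. Non-edges of $F$ are mapped to unexposed pairs of weight $p$, so the expected number of induced copies is at least $2cZ_F$. As $X_F^{\rm ind}\le n^h$, it is at least $cZ_F$ with probability at least $cn^{-h}$.

Lemma 2.1 now gives $\mathbb P(X_F^{\rm ind}\ge cZ_F)\ge e^{-Cr}$. Run the same argument with $r/C$ in place of $r$, and use (4.3). ∎

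*Proof of Proposition 4.2.* By Stirling's formula, with probability at least $e^{-\tau(S,w)}n^{-O(1)}$ the graph $G_{n,p}$ agrees with $w$ on $\langle S\rangle$ after a permutation of $[n]\setminus S$. Condition on any such outcome and apply Lemma 2.1 to the correspondingly permuted $w$. This proves (1). Part (2) follows from Lemma 2.2, Lemma 4.3 and Corollary 4.5. ∎

## 5. Bounding the number of hubs

In the next proposition and its proof, implicit constants depend only on $h,\gamma,\Lambda$, unless a subscript says otherwise.

**Proposition 5.1.** *For all $\Lambda$ and all small $\varepsilon,\theta>0$ there is $k_1$ such that the following holds. If $r_0\le\Lambda r$ in Proposition 3.1, then there is a model with at most $k_1$ hubs, cost at most $r_0+O(\varepsilon r)$, all loads at most $2\theta r$, and $|X_F(w)-x_F|=O(\varepsilon Z_F)$ for all $F$.*

We will keep a bounded set $S_0$ of hubs and replace the edges at the other hubs by their averages. This destroys some correlations, so we first show that the copies which rely on them are negligible.

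Let $(w,S,U)$ be a frame and let $S_0\subseteq S$. Suppose that some pairs disjoint from $S$ are *marked*, and so are some sets $J\subseteq S$ with $|J|\le h$ and $|J\setminus S_0|\ge2$. A position $x$ of a copy $\phi$ is *anchored* if $\phi_x\in U$ and $\phi(J_x)\not\subseteq S_0$. The copy is *wild* if, for some anchored $x$, either $\phi(J_x)$ is marked or an edge of $F$ at $x$ is mapped to a marked pair.

**Lemma 5.2.** *For all $B$ and $\varepsilon$ there is $c_0>0$ such that the following holds. Let $p\le n^{-\gamma}$ and $r\le Bn\log n$. Consider a $B$-frame in which all vertices of $U$ have load at most $\sqrt r$ and*
$$\sum_{e\text{ marked}}w_e+\sum_{J\text{ marked}}N(J)\le Br.$$
*If the wild copies of $F$ have weight at least $\varepsilon Z_F$, then $f_a(w)\ge c_0Z_F$ for some $a\notin S_0$.*

*Proof.* Otherwise, a diagonal argument gives an admissible sequence of counterexamples with $\max_{a\notin S_0}f_a=o(Z_F)$. We extract a profile and show that it can be improved by an arbitrarily large factor.

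**Step 1: the profile.** Choose a set $\Phi$ of wild copies of weight $\Sigma=\Omega(Z_F)$ with a common pattern, a common set $S_0'=\phi^{-1}(S_0)$, and a common witness of wildness at a position $x$. Apply Lemma 4.4. With positive probability its conclusions hold together with the following.

(a) *We have $s_v\to\infty$ for all $v\notin S_0'\cup U'$.* Indeed, an allowed order that starts with $v$ has $s_v^\prec\ge\Sigma/f_{\phi_v}$.

(b) *We have $s_y\ge r^c$ for all $y\in U'$.* By Corollary 4.5, each value of $\phi_y$ has probability $O(r^{-1/2})$. With probability $1-o(1)$, the observed value of $\phi|_{J_y}$ has probability at least $\ell^{-h-1}$. Now use an order that starts with $J_y$ and then $y$.

(c) *Either $s(\bar x)=O(r)$ and $|J_x\setminus S_0'|\ge2$, or $s(\bar e)t_e=O(r)$ for an edge $e=xv$ with $v\notin S'$.* This follows from (4.5) and the bound on the marks. In both cases $J_x\not\subseteq S_0'$.

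Fix such profiles and pass to a subsequence along which the following dichotomies hold.

- Each $s_v$ is either at most a fixed power of $\log n$ (then $v$ is *small*) or is $(\log n)^{\omega(1)}$ (then $v$ is *large*).
- Each of $s_v$, $1/t_e$, $s(\bar v)/r$ and $s(\bar e)t_e/r$ is bounded or tends to infinity.

Positions in $S'$ are small and positions in $U'$ are large. Let $\mathcal D$ be the set of small $v$ with $s_v\to\infty$.

Call $s(\bar e)t_e$ the *mass* of a free edge $e$, and $s(\bar v)$ the mass of a position $v$. Call either *light* if its mass is $O(r)$. By (4.1),
$$t_e=O(p)\ \text{ if }e\text{ is not light},\qquad s_y=O(np^{|J_y|})\ \text{ if }y\in U'\text{ is not light}.\tag{5.1}$$

Let $\mathcal K$ be the set of large positions that are light or meet a light edge. Let $P$ consist of the light edges and the non-free edges that meet $\mathcal K$. A *leaf* is a position in $\mathcal K$ that has a $P$-neighbour in $\mathcal D$ and no large $P$-neighbour. Let $\mathcal L$ be the set of leaves.

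**Step 2: $|\mathcal L|\ge|\mathcal D|$.** Let $R$ be a large fixed power of $\log n$. Start from $\sigma=s$ and process the light edges $e=uv$ in turn. Decrease $\sigma$ at the large endpoints of $e$, never below $R$, until either $\sigma_u\sigma_v$ has been multiplied by $t_e$ or all large endpoints have reached $R$. Afterwards $\sigma_u\sigma_v=O(r)$. Finally, set $\sigma_y=n$ for $y\in U'\setminus\mathcal K$; no edge of $P$ meets such a $y$. By (5.1),
$$\Sigma=O\Big(p^{e_F-|P|}\prod_v\sigma_v\Big).$$

Every $y\in\mathcal K$ has $\sigma_y=O(r)$, and $\sigma_y=O(r/R)$ if it has a large $P$-neighbour. Now multiply $\sigma$ by $R$ on $\mathcal D$ and divide it by $R$ on $\mathcal L$. Then $1\le\sigma_v=O(n)$, and every $uv\in P$ has $\sigma_u\sigma_v\le r(\log n)^{O(1)}$, with an exponent independent of $R$. By (4.2),
$$R^{|\mathcal D|-|\mathcal L|}\,\Sigma\le(\log n)^{O(1)}M_F\le(\log n)^{O(1)}Z_F.$$
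The exponent of $R$ is arbitrary, so $|\mathcal L|\ge|\mathcal D|$.

**Step 3: the improvement.** Return to $(s,t)$ and fix a large constant $T$. Divide $s_v$ by $T$ for every $v\in\mathcal D$. We compensate with two operations. Their case distinctions refer to the original profile.

*Operation 1* applies to $y\in\mathcal K$ with $d_y=|J_y\cap\mathcal D|\ge1$. If $y$ is light, multiply $s_y$ by $T^{d_y}$; the result is at most $s(\bar y)=O(n)$. Otherwise $y$ meets a light edge $e$, which must have $t_e\to0$, and we multiply $t_e$ by $T^{d_y}$. Every mass that involves the changed variable also involves $s(J_y)$, so no mass exceeds its original value.

*Operation 2* applies to a leaf $y$ with a light edge $e=yv$, where $v\in\mathcal D$. Note that $v\notin J_y$. If $t_e\to0$, multiply $t_e$ by $T$; this is offset by the division of $s_v$. Otherwise (4.1) gives $s(\bar y)s_v\log n=O(r)$. Hence $s(\bar y)=o(r/\log n)=o(n)$, and we multiply $s_y$ by $T$. Every light edge at $y$ ends at a small position. If that position is in $\mathcal D$, its division offsets the increase. If not, the mass of the edge is $o(r/\log n)$, as is the mass of $y$.

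Apply each operation once at every leaf where it applies. If $x$ is not a leaf, also apply Operation 1 at $x$; this is possible by (a) and (c). The two operations at one leaf use different divided factors. No light edge joins two of the positions treated, by the definition of a leaf. So the operations do not interfere.

Every light mass has either not increased or is $o(r/\log n)$. So the left sides of the light constraints in (4.1) are $O(r\log T)$. The variables in (5.1) are unchanged, so the other left sides vanish once the profile constant is large. We have obtained an $O(\log T)$-profile, with the implicit constant independent of $T$.

Each leaf admits at least one operation, and so gains a factor of at least $T$. The position $x$ gains one more. This is clear if $x$ is not a leaf. If $x$ is a leaf, then by (c) either $d_x\ge2$, or $x$ has a light edge to some $v\notin S'$. In the latter case $v$ is small, so $v\in\mathcal D$ by (a) and (b), and both operations apply at $x$.

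By Step 2, the new value is at least $T\Sigma$. By (4.3), it is $O((\log T)^{h^2}Z_F)$. For large $T$ this is a contradiction. ∎

*Proof of Proposition 5.1.* Start with the model $(S,w)$ of Proposition 3.1. If $r\ge n^{1+\gamma}$, we are done. Declaring that there are no hubs raises the cost by at most $n\log n+o(r)$ and leaves all loads at most $2n\log n$. So we may assume that $p\le n^{-\gamma}$ and $r\le n\log n/\min\{\varepsilon,\theta\}$.

**Step 1: preparation.** On pairs disjoint from $S$, replace $w_e$ by $p$ whenever $|w_e-p|\le\varepsilon p$. This changes each count by $O(\varepsilon Z_F)$ and increases no load. Mark the remaining pairs disjoint from $S$. By (2.1), the sum of $w_e\vee p$ over marked pairs is $O_\varepsilon(r)$.

Let $U$ be the set of vertices outside $S$ that have load at most $\sqrt r$ and at most $K=\lceil K_0/\varepsilon\rceil$ neighbours in $S$. Call the other vertices outside $S$ *special*. By (2.2), there are $O(\varepsilon r/\log n)$ special vertices. Only $O(\sqrt r)$ vertices have load above $\sqrt r$, so Lemma 4.3 shows that $(w,S,U)$ is an $O_\varepsilon(1)$-frame.

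A superscript $+$ will mean that all weights on pairs disjoint from $S$ are raised to at least $p$. This increases no cost or load.

**Step 2: averaging.** Given $S_0\subseteq S$, split $U$ into classes by neighbourhood in $S_0$. For $a\in U$ and $b\in S\setminus S_0$, let $w'_{ab}$ be the proportion of the class of $a$ that is adjacent to $b$. Elsewhere let $w'=w$. Put $g_b=\sum_{a\notin S}I_p(w'_{ab})$.

Let $\mathbf w$ be obtained from $w'$ by rounding the weights between $U$ and $S$ independently to $0$ or $1$, preserving their means. Let $m_A$ be the number of vertices of $U$ of type $A$ in $w$, and let $m_A'$ be the expected number in $\mathbf w$.

Choose a vertex $\mathbf a\notin S$ uniformly. Let $\zeta=\mathbf a$ if $\mathbf a$ is special, and let $\zeta=*$ otherwise. Consider the law, given $\zeta$, of the neighbourhood of $\mathbf a$ in $S_0$. Let $\mathcal E(S_0)$ be $n-|S|$ times its expected relative entropy with respect to $\mathrm{Ber}(p)^{S_0}$. The chain rule gives
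$$\mathcal E(S_0\cup\{b\})=\mathcal E(S_0)+g_b,\tag{5.2}$$
$$\mathcal E(S_0)+\sum_{b\in S\setminus S_0}g_b+\sum_A\psi(m_A,m_A')=\mathcal E(S)\le\tau(S,w)+n\mathrm H(\zeta)\le\tau(S,w)+O(\varepsilon r).\tag{5.3}$$

Let $\theta'\le\theta$ be a small constant, chosen below. Begin with $S_0$ equal to the set of hubs $a$ with $f_a(w^+)\ge\theta'Z_F$ for some $F$. While some $b$ has $g_b>\theta'r$, move it to $S_0$. By Corollary 4.5, (5.2) and (5.3), we finish with $|S_0|=O(1/\theta')$.

The model $(S_0,w')$ has all loads at most $2\theta'r$. By convexity, $\tau(S_0,w')\le\mathcal E(S_0)+o(r)$, where the error accounts for the vertices of $S\setminus S_0$. So (5.3) shows that the cost of the model is at most $r_0+O(\varepsilon r)$. It remains to compare $X_F(w')$ with $X_F(w)$.

**Step 3: wild copies.** Let $K'=h+hK/\varepsilon$. For $|J|\le h$, put
$$N'(J)=\sum_{A\supseteq J}m_A',\qquad N^\circ(J)=\sum_{A\supseteq J,\,|A|\le K'}m_A'.$$
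Each $a\in U$ has $\sum_{b\in S}w'_{ab}\le K$. So, given any $h$ or fewer of its edges to $S$ in $\mathbf w$, it has more than $K'$ such edges with probability at most $\varepsilon/h$. In particular, $N^\circ(J)\ge(1-\varepsilon)N'(J)$.

By subadditivity and (5.3), $\sum_J\psi(N(J),N^\circ(J))=O_\varepsilon(r)$. Mark $J$ if $|J\setminus S_0|\ge2$ and $|N(J)-N^\circ(J)|>\varepsilon N^\circ(J)$. By (2.1), the sum of $N(J)+N'(J)$ over marked sets is $O_\varepsilon(r)$. If $|J\setminus S_0|\le1$, then $N(J)=N'(J)$. Hence
$$N(J)=(1\pm2\varepsilon)N'(J)\qquad\text{for every unmarked }J.\tag{5.4}$$

None of these constants depends on $\theta'$. Vertices outside $S$ have influence $o(Z_F)$ in $w^+$, by Corollary 4.5. So for small $\theta'$, Lemma 5.2 shows that the wild copies have weight less than $\varepsilon Z_F$ in $w^+$.

We claim the same for $w'^+$, where wildness still refers to $S,U,S_0$. Obtain $w''$ from $\mathbf w^+$ by deleting all edges to $S$ at each vertex of $U$ that has more than $K'$ of them. By convexity and (5.3),
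$$\sum_A\kappa(m_A',12\bar n_A)\le\mathcal E(S_0)+\sum_bg_b=O(r).$$
With probability $1-n^{-\omega(1)}$, every $J$ has at most $2N'(J)+\log^2n$ common neighbours in $U$. Apply (4.4) to $m'_A$ and $K'$. It shows that $(w'',S,U)$ then satisfies the assumptions of Lemma 5.2, with $B$ independent of $\theta'$.

Suppose that the wild copies have weight at least $\varepsilon Z_F$ in $w'^+$. Their expected weight in $w''$ is then at least $\varepsilon Z_F/2$. By Corollary 4.5, it is at least $\varepsilon Z_F/4$ with probability bounded below. Lemma 5.2 then gives $\mathbb E\sum_{a\notin S_0}f_a(\mathbf w^+)^2\ge c_1Z_F^2$, with $c_1>0$ independent of $\theta'$. On the other hand, apply Lemma 2.2, and apply Lemma 4.3 and Corollary 4.5 to the model $(S_0,w'^+)$. They bound the same expectation by $O(\theta'Z_F^2)$. For small $\theta'$ this is a contradiction, and the claim follows.

**Step 4: the other copies.** Call a copy *scarce* if some anchored $x$ has an unmarked set $J=\phi(J_x)$ with $N(J)\le\log n$. In both $w^+$ and $w'^+$, every $a\in U$ has $f_a^*=O(Z_F/\sqrt r)$. Summing over $J$ and $a$, and using (5.4), the scarce copies have weight $O(\ell^h\log n\cdot Z_F/\sqrt r)=o(Z_F)$ in both.

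Define a modified count $X_F^\flat$ as follows. Sum only over the copies in which every anchored $x$ has $\phi(J_x)$ unmarked and $N(\phi(J_x))>\log n$. In each copy, use the weight $p$ for every free edge at an anchored position. Unmarked pairs disjoint from $S$ already have weight $p$, so only wild and scarce copies are affected. Hence $|X_F-X_F^\flat|\le(\varepsilon+o(1))Z_F$ for both $w$ and $w'$.

Finally, fix the set of anchored positions and the images of all other positions. Edges that avoid the anchored positions have the same weights in $w$ and $w'$. Summing over the images of the anchored positions gives a common power of $p$ times $\prod_x(N(\phi(J_x))-O(1))$ for $w$, and times $\prod_x(N'(\phi(J_x))-O(1))$ for $w'$. The terms $O(1)$ account for injectivity. By (5.4), $X_F^\flat(w')=(1+O(\varepsilon))X_F^\flat(w)$. Therefore $|X_F(w')-X_F(w)|=O(\varepsilon Z_F)$. ∎

## 6. Bounding the number of blocks

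In this section we prove Theorem 1.3. The following lemma takes the place of the regularity lemma.

**Lemma 6.1.** *Let $g_1,\dots,g_d$ be nonnegative functions on a finite set $V$, and let $0<\xi\le1$. There is a multiset of $|V|$ elements of $V$, at most $(d+1)^2/\xi$ of them distinct, on which each $g_j$ has sum $(1\pm\xi)\sum_Vg_j$.*

*Proof.* Keep the elements $a$ with $g_j(a)>\frac{\xi}{d+1}\sum_Vg_j$ for some $j$. There are at most $d(d+1)/\xi$ of them. By Carathéodory's theorem, the others can be replaced by at most $d+1$ of themselves, with nonnegative real multiplicities that preserve their number and all $d$ sums. Round these multiplicities up or down, preserving their total. ∎

*Proof of Theorem 1.3.* By Proposition 4.1, $b_F\ge cZ_F$. So part (2) follows from Proposition 4.2 and Chebyshev's inequality, once $\eta$ is small.

For part (1), some value $(x_F)$ of the counts that corresponds to a point of $\mathcal A$ has probability at least $n^{-O(1)}\mathbb P(\mathbf X\in\mathcal A)$. Let $T$ be a large integer. Apply Proposition 5.1 with $1/T$ in place of $\varepsilon$ and with $\theta=T^{-3}$, and let $(S,w)$ be the resulting model. Implicit constants below do not depend on $T$ or $|S|$.

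Colour the vertices outside $S$ independently and uniformly with $T$ colours. A copy is *rainbow* if it uses no colour twice. By the inequalities of Markov, Chebyshev and Chernoff respectively, some colouring has these three properties.

- For every $F$, the copies that are not rainbow have weight $O(Z_F/T)$.
- The vertices of each colour have total load $O(r/T)$.
- Each colour contains at most $2n_A/T+\log^2n$ vertices of each type $A$.

Reset all monochromatic pairs to weight $p$. A *cell* is the set of vertices with a given type and colour. There are at most $2^{k_1}T$ cells, and we process them one at a time.

For a vertex $a$ of the current cell, consider the weight of the rainbow copies of each $F$ through $a$, and the sum of $I_p(w_{ab})$ over the vertices $b$ of each colour. Apply Lemma 6.1 to these functions with $\xi=2^{-k_1}T^{-2}$. Replace the cell by the resulting multiset of clones, with weight $p$ between them. A rainbow copy meets the cell at most once. So every rainbow count, and the cost between any two colours, changes by a factor $1\pm\xi$. The numbers $n_A$ do not change.

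Clones of one vertex remain twins when later cells are processed. So the final model $(S,w^*)$ has boundedly many blocks. Its cost is at most $1+O(1/T)$ times the original cost, and its rainbow counts are within the same factor of the original ones. Each colour, and hence each vertex, still has load $O(r/T)$.

It remains to bound the copies in $w^*$ that are not rainbow. Fix a colour and replace each of its vertices by $T$ clones, with weight $p$ between them. The resulting weighted graph has at most $4n$ vertices, and its pairs disjoint from $S$ have total cost $O(r)$. Its type counts are at most $3n_A+T\log^2n$, so by subadditivity it satisfies the assumption of Lemma 4.3. By Corollary 4.5, its count of $F$ is $O(Z_F)$.

Each copy in $w^*$ that uses this colour twice has been replicated at least $T^2$ times. So such copies have weight $O(Z_F/T^2)$ in $w^*$. Summing over the colours gives $|X_F(w^*)-x_F|=O(Z_F/T)$. Taking $T$ large in terms of $\varepsilon$ and $\eta$ proves (1). ∎

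## 7. The limit of the variational problem

We use Wilkie's theorem [22]: every subset of $\mathbb R$ that is definable in $(\mathbb R,+,\cdot,<,\exp)$ is a finite union of points and intervals.

*Proof of Theorem 1.2.* Fix $x$. Let $\underline J(\varepsilon)$ and $\overline J(\varepsilon)$ be the lower and upper limits of $-r^{-1}\log\mathbb P(\mathbf X\in\{x\}^\varepsilon)$. We claim that
$$\overline J(4\varepsilon)\le\underline J(\varepsilon)+4\varepsilon.\tag{7.1}$$
Assume that $J=\underline J(\varepsilon)$ is finite, and let $\eta$ be small. By Theorem 1.3(1), there is $k$ such that for infinitely many $n$ some $k$-block model has
$$\text{cost}\le(J+2\varepsilon)r,\qquad\text{all loads}\le\eta r/2,\qquad\mathbf X(w)\in\{x\}^{2\varepsilon}.\tag{7.2}$$
Fix a large integer $t$, and split the blocks of size less than $t$ into singletons.

A *relaxed model* has at most $kt$ blocks, whose sizes sum to $n$ and are either $1$ or real numbers at least $t$. Its cost, loads and counts are given by the same formulas in the sizes and weights as for a block model. The existence of a relaxed model satisfying (7.2) is a first-order statement about the real number $n$. It holds on an unbounded set, so by Wilkie's theorem it holds for all large $n$.

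For integer $n$, round the sizes up or down, preserving their sum. The counts, the loads and $\sum I_p(w_e)$ are nonnegative combinations of products of falling factorials of the sizes. So they change by factors $1+O(1/t)$. The term $\tau$ changes by $O_{k,t}(\log n)$. For large $t$, it follows that $\Psi_{kt,\eta}(\{x\}^{3\varepsilon})\le(J+3\varepsilon)r$ for all large $n$. Theorem 1.3(2) now gives (7.1).

Thus $\underline J(\varepsilon)$ and $\overline J(\varepsilon)$ have the same limit as $\varepsilon\to0$. By both parts of Theorem 1.3, this limit is $I(x)$. By [14, Theorem 4.1.11], $\mathbf X$ satisfies a weak large deviation principle with rate $I$. Proposition 4.1 gives exponential tightness, so the full principle holds and $I$ is good.

Finally, $Z_F$ is the value of an optimisation problem in boundedly many variables, so it is tame when $p$ and $r$ are. By Proposition 4.1, a constant multiple of $Z_F$ can serve as $b_F$. ∎

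*Proof of Theorem 1.4.* Let $h=v_H$ and $\mu=\mathbb EX\sim n^hp^{e_H}$. Put $r_\delta=-\log\mathbb P(X\ge(1+\delta)\mu)$.

Since $X\le X_H$, Theorem 1.1 gives $r_\delta=\Omega(np^{m(H)})$, and also $r_\delta=\Omega(n^2p^\Delta)$ when $p\ge n^{-1/\Delta}$. For each fixed $\xi\in(0,1)$ we have $Z_H(\xi n^2)\ge(\xi n^2/L)^{h/2}\gg\mu$. So Proposition 4.1 gives $r_\delta=o(n^2)$. Hence $r_\delta$ and its constant multiples are admissible, with $\gamma=1/(h+1)$.

Proposition 4.1 at speed $r_\delta/2$ shows that $cZ_H(r_\delta/2)<(1+\delta)\mu$. So by (4.3), at any speed $\Theta(r_\delta)$ we have
$$z_F\le z_H=O(\mu)\qquad\text{for all }F\supseteq H.\tag{7.3}$$

**Part (1).** Apply Theorem 1.3(1) with $r=r_\delta$, $b_F=z_F$ and a small error. By (1.1) and (7.3), we get $\Psi_k(\delta-\varepsilon)\le(1+\varepsilon)r_\delta$.

For the other inequality we may assume that $\Psi_k(\delta+\varepsilon)\le r_\delta$. In an optimal model, $X(G_w)\ge(1+\delta)\mu$ with probability at least $\varepsilon\mu/n^h$. Proposition 4.2(1) gives $r_\delta\le\Psi_k(\delta+\varepsilon)+o(r_\delta)$.

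**Part (2).** We first show that $r_{\delta'}=O(r_\delta)$ for all $\delta,\delta'>0$. Put $r=r_\delta$. By part (1), there is a model with $O(1)$ hubs, cost $O(r)$ and $X_H(w)\ge(1+\delta/2)\mu$. For small $\xi>0$, the copies that avoid the hubs and use only weights at most $(1+\xi)p$ contribute at most $(1+\delta/4)\mu$.

So there is a set of copies of weight $\Omega(\mu)$, with a common pattern, of one of the two kinds below. Lemma 4.4 gives a $B$-profile of value $\Omega(\mu)$ with $B=O(1)$. Fix a large constant $T$.

- Some position $v$ is mapped to hubs. Then $s_v=O(1)$, and we multiply $s_v$ by $T$.
- No position is mapped to hubs, and some edge $e$ is mapped to pairs of weight above $(1+\xi)p$. By (2.1) and (4.5), we may assume that $s(e)t_e=O(r)$. If $t_e\le1/T$, multiply $t_e$ by $T$. Otherwise $s(e)=o(n^2)$, so some endpoint $v$ has $s_v=o(n)$, and we multiply $s_v$ by $T$.

In each case we obtain a $B$-profile for a speed $O_T(r)$, with value $\Omega(T\mu)$. For large $T$, (4.3) and Proposition 4.1 give $r_{\delta'}=O(r_\delta)$.

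Now let $c$ be the constant of Proposition 4.1, and define the tame function
$$r^*=\inf\{r\ge1:Z_H(r)\ge3\mu/c\}.$$
The argument just given shows that $r^*=O(r_1)$. The inequality before (7.3) shows that $r^*\ge r_1/2$. Hence $r_\delta=\Theta(r^*)$ for every $\delta>0$.

Apply Theorem 1.2 at speed $r^*$. Take $b_F$ to be a large constant times $\mu$ for $F\supseteq H$, which is allowed by (7.3), and take $b_F=n^h$ otherwise. By (1.1) and the contraction principle, $X/\mu$ satisfies a large deviation principle with a good rate function $I_H$. The nondecreasing function $\delta\mapsto\inf_{y\ge1+\delta}I_H(y)$ is continuous outside a countable set. At each point of continuity it equals $\lim r_\delta/r^*$, which is finite and positive. ∎
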